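# Zeros of planar orthogonal polynomials with point charges converge to a mother body

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study polynomials orthogonal for a Gaussian weight with finitely many point charges, of arbitrary positions and strengths. Every limit of their zero distributions is a mother body of the droplet, supported on finitely many analytic arcs and points. For macroscopic charges with integer exponents, the full sequence converges and a minimum principle characterizes the limit. No symmetry, genericity or topological assumption is needed. This proves the mother body conjecture of Berezin, Kuijlaars and Parra for their point-charge potentials. We also show that zeros can fill a disc when the potential is real analytic except on one circle far from the droplet.

## 1. Introduction

Fix distinct points $a_1,\dots,a_d\in\mathbb C$ and real exponents $m_j=m_j(n)$ with $\inf_n m_j>-1$ and $m_j/n\to c_j\ge0$. Let $P_n$ be the monic orthogonal polynomial of degree $n$ for

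$$\langle f,g\rangle=\frac n\pi\int_{\mathbb C}f\bar g\,\prod_{j=1}^d|z-a_j|^{2m_j}\,e^{-n|z|^2}\,dA .$$

Let $\nu_n$ be its normalized zero counting measure. A Gaussian factor $e^{-N|z|^2}$ with $N/n$ fixed reduces to this case by dilation.

Write $g_\mu(z)=\int\log|z-w|\,d\mu(w)$, and let $C_\mu=2\partial g_\mu$ be the Cauchy transform. The equilibrium measure of

$$Q(z)=|z|^2-2\sum_j c_j\log|z-a_j|$$

is $\sigma=\pi^{-1}1_K\,dA$, where the compact set $K$ is the *droplet*. We call a probability measure $\nu$ a *mother body* of $K$ if:

- its support is a finite union of points and real-analytic arcs;
- $g_\nu\le g_\sigma$ everywhere, with equality on the unbounded component of $\mathbb C\setminus K$.

This strengthens the notion of "skeleton" in [LY1]. The support may separate the plane, as it does already for $d=1$.

### Previous results

The central question, raised in various forms in [E, BH, LY1], is whether the zeros concentrate on such a skeleton. Berezin, Kuijlaars and Parra [BKP] conjectured that they accumulate on a system of curves for all real-analytic potentials, explicitly including the $Q$ above. For these potentials the known cases are:

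- one macroscopic charge, by Balogh, Bertola, Lee and McLaughlin [BBLM];
- one fixed or exponentially small exponent, by Lee and Yang [LY1];
- several fixed exponents at points of the unit disc, by Lee and Yang [LY2], in which case the droplet is the disc;
- two equal, symmetrically placed macroscopic charges in a range of parameters, by Kieburg, Kuijlaars and Lahiry [KKL].

These works obtain strong asymptotics by Riemann–Hilbert analysis. The general theory of Hedenmalm and Wennman [HW] describes $P_n$ outside the droplet and near its boundary, but does not locate the zeros.

### New results

**Theorem 1.** The sequence $(\nu_n)$ is tight, and every weak limit point $\nu$ is a mother body of $K$. Its Cauchy transform satisfies a nontrivial polynomial equation almost everywhere.

In this generality subsequences are unavoidable. By [LY1], letting $m_1$ alternate between $0$ and $1$ gives two different limits.

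**Theorem 2.** Suppose that all $c_j>0$ and all $m_j$ are integers. Then $\nu_n$ converges weakly to a mother body $\nu$ that depends only on the $a_j$ and $c_j$. The Zariski closure of $\{(z,\bar z):z\in\partial K\}$ is a curve $F(z,y)=0$ of degree $d+1$ in $y$, and

$$F\Big(z,\ \sum_j\frac{c_j}{z-a_j}+C_\nu(z)\Big)=0\quad\text{a.e.}$$

The droplet may be disconnected, have holes, or have singular boundary points. Proposition 4.6 gives the minimum principle that singles out $\nu$.

The description of the support comes from a general theorem.

**Theorem 3.** Let $\nu$ be a compactly supported positive measure with $G(z,C_\nu(z))=0$ a.e., for some polynomial $G\ne0$. Then $\operatorname{supp}\nu$ is a finite union of points and real-analytic arcs. Along each arc there are two branches $\eta_i,\eta_j$ of $G=0$ with $\operatorname{Re}((\eta_i-\eta_j)\,dz)=0$ and $d\nu=\frac1{2\pi}|\eta_i-\eta_j|\,|dz|$.

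Borcea and Bøgvad [BB] proved the local statement at generic points. Björk, Borcea and Bøgvad [BBB] treat measures whose support is assumed to have zero area. As Shapiro [S] stresses, their result does not give the conclusion from the equation alone. Theorem 3 removes that assumption.

**Theorem 4.** For every $R\ge2$ there is a smooth strictly convex potential $Q$ on $\mathbb C$ with the following properties. It equals $|z|^2$ on $|z|\le R$, is real analytic off the circle $|z|=R$, and has the unit disc as its droplet. The zero distributions for the weight $e^{-nQ}$ converge to a measure with area density $R/(2\pi|z|)$ on a disc about $0$.

Thus analyticity on a neighbourhood of the droplet, however large, does not imply the conjecture. We do not settle it for general potentials analytic on all of $\mathbb C$, and we do not prove strong asymptotics.

## 2. Proof of Theorem 3

Let $H_1,\dots,H_k$ be harmonic on an open set $U$, with pairwise distinct gradients at every point. Call a piecewise $C^1$ path *transversal* if, for each $i\ne j$, the derivative of $H_i-H_j$ along it has one strict sign. This includes the one-sided derivatives at corners.

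**Lemma 2.1.** Let $u$ be subharmonic on $U$ with $\nabla u\in\{\nabla H_1,\dots,\nabla H_k\}$ a.e. Let $\Omega_i$ be the open set where $u-H_i$ is locally constant. Then $\bigcup\Omega_i$ has full measure, and $u-H_i$ is nondecreasing along every transversal path starting in $\Omega_i$.

*Proof.* The function $u$ is locally Lipschitz. Suppose first that $\partial_eH_1<\dots<\partial_eH_k$ on $U$ for all $e$ in an open cone $\mathcal K$. We show by induction on $k$ that $\bigcup\Omega_i$ has full measure and that

$$[z,z']\subset U,\quad z'-z\in\mathcal K,\quad z\in\Omega_i,\quad z'\in\Omega_j\quad\Longrightarrow\quad i\le j.\tag{1}$$

The case $k=1$ is trivial. For the inductive step we use the logarithm trick of Bergkvist and Rullgård [BR].

Let $E=\{\nabla u=\nabla H_k\}$, fix $e\in\mathcal K$, and put $\Phi=2e\,\partial(H_k-u)$. Then $\Phi=0$ on $E$, $\operatorname{Re}\Phi>0$ a.e. off $E$, and $\bar e\,\bar\partial\Phi\le0$. For a mollification $\Phi_\epsilon$ and $\delta>0$,

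$$\operatorname{Re}\big(\bar e\,\bar\partial\log(\Phi_\epsilon+\delta)\big)=\bar e\,\bar\partial\Phi_\epsilon\cdot\operatorname{Re}\frac1{\Phi_\epsilon+\delta}\le0 .$$

Let $\epsilon\to0$, divide by $\log\delta$, and let $\delta\to0$. Since $\log(\Phi+\delta)/\log\delta\to1_E$ locally boundedly, we get $\partial_e1_E\ge0$.

Let $E^*$ be the essential support of $1_E$. Comparing Lebesgue points near $z$ and $z'$ shows that $z'\in\Omega_k$ whenever $z\in E^*$, $[z,z']\subset U$ and $z'-z\in\mathcal K$. So $E^*\setminus\Omega_k$ meets each segment in $U$ of direction $e$ at most once, and is null. If $j<k$ in (1), the segment avoids $E^*$. Both assertions now follow by induction on $U\setminus E^*$.

In general, every point has a neighbourhood where this special case applies, so $\bigcup\Omega_i$ has full measure. Given a transversal path, number the $H_i$ by increasing derivative along it. Statement (1) applies to short chords of each smooth piece, and it extends to the closures $\overline\Omega_i$ because $\mathcal K$ is open. Hence the labels $j$ of the closures containing the moving point are nondecreasing.

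Apart from finitely many times the label $j$ is therefore unique, and then the point lies in $\Omega_j$. There $u-H_i$ has the same derivative along the path as $H_j-H_i$. This is nonnegative because $j\ge i$. ∎

Now let $\eta_1,\dots,\eta_k$ be the distinct branches of $G=0$. Off a finite set they are locally holomorphic and take distinct values. Put $H_i=\operatorname{Re}\int\eta_i\,dz$, and fix a large square containing $\operatorname{supp}\nu$ in its interior.

**Lemma 2.2.** There are finitely many simply connected open semialgebraic cells, avoiding the exceptional points and with dense union in the square, with the following property. From any point of a cell, a dense subset of the cell can be reached by transversal paths within the cell.

*Proof.* Choose Cartesian coordinates $(x,t)$ in which no $\partial_t(H_i-H_j)$ vanishes identically. This excludes finitely many directions. The level curves of $H_i-H_j$ have slope $-\partial_x(H_i-H_j)/\partial_t(H_i-H_j)$, which is semialgebraic.

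Cylindrical decomposition [BCR] gives cells $\{\alpha<x<\beta,\ \gamma_1(x)<t<\gamma_2(x)\}$, with $\gamma_1,\gamma_2$ analytic and semialgebraic, on each of which:

- the branches are single valued and no $\partial_t(H_i-H_j)$ vanishes;
- any two slopes are either identical or nowhere equal.

Replace $t$ by $(t-\gamma_1)/(\gamma_2-\gamma_1)$, which preserves these properties. Let $v_1<\dots<v_M$ be the distinct slopes in the new coordinates. If $v_m\not\equiv0$, its zero set is semialgebraic of dimension at most one, so its closure meets the lines $t=0,1$ in finitely many points. Cut the cell vertically at all these points.

Take $(x_0,t_0)$ in one of the resulting cells, and an abscissa $x_1>x_0$ of that cell. The case $x_1<x_0$ is symmetric. For small $\epsilon$, each $v_m\not\equiv0$ has constant sign on each horizontal side of the rectangle $[x_0,x_1]\times[\epsilon,1-\epsilon]$. Extend the slopes from this rectangle to $[x_0,x_1]\times\mathbb R$, constant in $t$ above and below it.

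Define $v_\lambda$ for $\lambda\in[1,M]$ by linear interpolation. Put $v_\lambda=v_1+\lambda-1$ for $\lambda<1$, and $v_\lambda=v_M+\lambda-M$ for $\lambda>M$. Solve $t'=v_\lambda(x,t)$ with $t(x_0)=t_0$. The endpoint $t(x_1)$ is continuous in $\lambda$ and takes every real value. So all but $M$ endpoints in $(\epsilon,1-\epsilon)$ are reached with $\lambda\notin\{1,\dots,M\}$. Such a curve is transversal wherever it lies in the rectangle.

If the curve reaches height $1-\epsilon$, then $v_\lambda(x,1-\epsilon)=0$ at the abscissa of its maximum. Hence no $v_m$ vanishes identically, and $-v_m$ has the sign of $\lambda-m$ along the whole top side. We may therefore replace the part between the first and last visits to that side by a horizontal segment, preserving transversality. Do the same at the bottom. Letting $\epsilon\to0$ proves the lemma. ∎

Apply both lemmas to $u=g_\nu$. In each cell, $u-H_i$ attains its minimum $t_i$ at every point of $\Omega_i$. Hence, throughout the cell,

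$$u=\max_{i:\,\Omega_i\ne\emptyset}(H_i+t_i).$$

Near any point of the closed cell, $H_i$ is piecewise the real part of a convergent Puiseux series plus a multiple of a logarithm. So $u$ is definable in the structure $\mathbb R_{\rm an,exp}$ on the cells, and by continuity on the square minus a finite set. The set $\operatorname{supp}\nu$, where $u$ fails to be locally harmonic, is then definable and has empty interior.

By [DM], every definable set is a finite union of analytic cells. Thus the support is a finite union of points and analytic arcs. After subdividing the arcs, $u$ equals $H_i+t_i$ on one side of an arc and $H_j+t_j$ on the other. Continuity of $u$ and the jump of its normal derivative give the last assertion of Theorem 3. ∎

## 3. Proof of Theorem 1

### Exponents

A sequence of holomorphic functions $f_n$ has *exponent* $u$ if $n^{-1}\log|f_n|\to u$ in $L^1_{\rm loc}$ with $u$ subharmonic. We allow $u\equiv-\infty$, meaning locally uniform divergence to $-\infty$. We use the following standard facts [H, §3.2].

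- If $n^{-1}\log|f_n|$ is locally bounded above, a subsequence has an exponent.
- If $u\not\equiv-\infty$, the gradients also converge in $L^1_{\rm loc}$.
- (Hartogs' lemma.) If $u\le h$ on a compact set and $h$ is continuous, then $|f_n|\le e^{nh+o(n)}$ there. By Cauchy's estimate, the same holds for each fixed derivative of $f_n$.

Suppose $f_n=q_ne^{nbz}$, where $q_n$ is a polynomial of degree $O(n)$, and suppose $u\not\equiv-\infty$. Then

$$n^{-s}f_n^{(s)}/f_n\to(2\partial u)^s\quad\text{locally in measure}.\tag{2}$$

For $s=1$ this is convergence of gradients. For $s\ge2$, summing over the zeros $z_i$, we have on any disc

$$\int\Big|n^{-s}\sum_i(z-z_i)^{-s}\Big|^{3/(2s)}dA=O(n^{-1/2}).$$

So $n^{-s}(\log f_n)^{(s)}\to0$ in measure, which gives (2).

### Potential theory

There is a constant $\ell$ such that the $C^1$ function $\varphi=g_\sigma+\ell$ satisfies $\varphi\le Q/2$, with equality on $K$. It is the largest subharmonic minorant of $Q/2$ that is at most $\log|z|+O(1)$ at infinity [ST, Ch. I; HM].

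Let $p_n$ be polynomials of degree at most $n+O(1)$ with $\|p_n\|=1$. The submean inequality away from the $a_j$ and the maximum principle show that $n^{-1}\log|p_n|$ is locally bounded above. They also show that every exponent is at most $Q/2$, hence at most $\varphi$. Thus, for fixed $a$ and $l$,

$$|p_n(a)|\le e^{n\varphi(a)+o(n)},\qquad |\text{coefficient of }z^{n+l}\text{ in }p_n|\le e^{n\ell+o(n)}.\tag{3}$$

The second bound is Cauchy's estimate on large circles.

Conversely, let $T_n$ be monic of degree $n+O(1)$, with zeros in $K$ distributed asymptotically as $\sigma$. Hartogs' lemma and the Gaussian tail give

$$\|T_n\|\le e^{-n\ell+o(n)}.\tag{4}$$

This remains true after multiplying $T_n$ by a fixed polynomial.

Since $P_n$ has least norm among monic polynomials of its degree, $\|P_n\|=e^{-n\ell+o(n)}$. So any exponent $u$ of $P_n$ satisfies $u\le g_\sigma$. By Jensen's formula its mean on a large circle $|z|=R$ is at least $\log R$, which is the mean of $g_\sigma$. By the maximum principle, $u=g_\sigma$ on the unbounded component of $\mathbb C\setminus K$. Therefore $u=g_\nu$ for a compactly supported probability measure $\nu$, and $\nu_n\to\nu$ weakly along the subsequence.

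### The algebraic equation

We use a dimension count in the style of Burchnall and Chaundy. Put

$$A=\prod_{j=1}^d(z-a_j),\qquad D=\frac1n\Big(\frac d{dz}+\sum_j\frac{m_j}{z-a_j}\Big).$$

For polynomials $f,g$ with $A\mid f$, integration by parts gives $\langle Df,g\rangle=\langle f,zg\rangle$. The boundary term on a circle of radius $r$ about $a_j$ is $O(r^{2+2m_j})$ and tends to zero.

Let $\mathcal E(p,q)$ be the space of polynomials of degree less than $n-p$ that are divisible by $A^q$. If $f\perp\mathcal E(p,q)$, then $zf\perp\mathcal E(p,q+1)$. If also $A\mid f$, then $Df\perp\mathcal E(p+1,q)$.

Since $P_n\perp\mathcal E(0,0)$, the $(M+1)^2$ polynomials

$$z^rD^s(A^MP_n),\qquad 0\le r,s\le M,$$

are orthogonal to $\mathcal E(M,(d+1)M)$. Their degrees are at most $n+(d+1)M$. For large $n$ they therefore lie in a space of dimension $1+M+M(d+1)^2$, and for $M=(d+1)^2$ they are linearly dependent.

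Normalize the relation so that its largest coefficient has modulus one. Divide by $A^MP_n$ and pass to a subsequence. By (2), there is a polynomial $G\ne0$ with

$$G\Big(z,\sum_j\frac{c_j}{z-a_j}+C_\nu(z)\Big)=0\quad\text{a.e.}$$

Clearing denominators and applying Theorem 3 proves Theorem 1. ∎

## 4. Proof of Theorem 2

If $d=1$ and $a_1=0$, then $P_n=z^n$, $K$ is an annulus, and the theorem holds with $F=(zy-c_1)(zy-c_1-1)$. We exclude this case from now on.

We embed $P_n$ in a system of $d+1$ entire functions and record the exponents of all their rational linear combinations. These form an object that we call a profile. We then show that every subsequential limit is the smallest profile. Viewing WKB limits as families of non-archimedean norms is an idea from [KNPS].

Put $k=d+1$ and

$$a_0=0,\qquad m_0=n+\sum_{j\ge1}m_j,\qquad c_0=1+\sum_{j\ge1}c_j,\qquad W=\prod_{j\ge1}(z-a_j)^{m_j}.$$

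Let $e_0,\dots,e_d$ be the standard basis of $\mathbb Q^k$. Put $\mathbf s_0=\sum_je_j$, and $\mathbf s_j=e_0$ for $j\ge1$. For $J\subset\{0,\dots,d\}$ put

$$\Theta_J=\sum_{j\in J}\big(\operatorname{Re}\bar a_jz+c_j\log|z-a_j|\big),\qquad\Theta=\Theta_{\{0,\dots,d\}}.$$

### 4.1 The Hermite–Padé system

We use the type I problem of [BKP, Theorem 2.1(d)], rederiving what we need. Let $\mathcal Y_l$ be the space of rows $f=(f_0,\dots,f_d)$ such that, for every $j=0,\dots,d$:

- $f_j=q_je^{n\bar a_jz}$, where $q_j$ is a polynomial of degree at most $m_j+l$;
- $f\cdot\mathbf s_j$ vanishes to order at least $m_j$ at $a_j$.

Let $\lambda_j(f)$ be the coefficient of $z^{m_j+l}$ in $q_j$.

Write $(p,q)=\frac n\pi\int p\bar q\,e^{-n|z|^2}dA$, with norm $\|\cdot\|_*$. Then $\|P\|=\|WP\|_*$ and $(p,z^se^{n\bar az})=n^{-s}p^{(s)}(a)$. The vanishing condition at $a_0$ gives

$$(p,f_0)=-\sum_{j\ge1}(p,f_j)\qquad(\deg p<m_0).\tag{5}$$

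If $f\in\mathcal Y_{-1}$, taking $p=f_0$ gives $f_0=0$. Hermite interpolation in (5) then gives $f=0$. Counting conditions gives $\dim\mathcal Y_0\ge k$. So $\mathcal Y_0$ has a basis $Y_0,\dots,Y_d$ with $\lambda_j(Y_i)=\delta_{ij}$. By (5), $Y_{00}=WP_n$. Comparing degrees and zeros,

$$\det(Y_{ij})=\prod_{j=0}^d(z-a_j)^{m_j}e^{n\bar a_jz}.\tag{6}$$

The row $zAY_i'/n$ lies in $\mathcal Y_k$. Subtracting its top terms successively gives

$$zA\,Y_i'/n=\sum_j\Gamma_{ij}Y_j,\tag{7}$$

where the $\Gamma_{ij}$ are polynomials of degree at most $k$.

Put $S=\sum_{j\ge1}c_j/(z-a_j)+C_\sigma$. Let $O_0$ be the unbounded component of $\mathbb C\setminus K$. For $j\ge1$, let $O_j$ be the component containing $a_j$.

**Lemma 4.1.** There are real numbers $\rho_j$ such that:

1. $\|Y_{j0}\|_*=e^{n\rho_j+o(n)}$;
2. the coefficients of $\Gamma_{ij}$ have modulus at most $e^{n(\rho_i-\rho_j)+o(n)}$;
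3. every exponent $u$ of $Y_{j0}$ satisfies $2\partial u=S$ on $O_j$.

*Proof.* Put $\rho_0=-\ell$. For $j\ge1$ put

$$\rho_j=\varphi(a_j)+\lim_n n^{-1}\log|n^{-m_j}W^{(m_j)}(a_j)|,$$

where the limit exists by Stirling's formula. We claim that, for fixed $l\ge0$,

$$|\lambda_j(f)|\le e^{-n\rho_j+o(n)}\|f_0\|_*\qquad(f\in\mathcal Y_l).\tag{8}$$

For $j=0$ this is (3). For $j\ge1$ take $p=WT_nA^{l+1}/(z-a_j)$ in (5), with $\deg T_n=n-d(l+1)$. Only the $j$th term on the right survives, and its modulus is $|\lambda_j(f)|e^{n(\rho_j-\ell)+o(n)}$. Cauchy–Schwarz and (4) give (8).

This gives the lower bound in part 1. For $j=0$, parts 1 and 3 were proved in Section 3. For $j\ge1$ write $Y_{j0}=WP$ and take $p=WP$ in (5). This gives

$$\|P\|^2=|n^{-m_j}W^{(m_j)}(a_j)P(a_j)|.$$

With (3), this proves the upper bound in part 1. It also shows that $|P(a_j)|/\|P\|=e^{n\varphi(a_j)+o(n)}$. So every exponent of $P/\|P\|$ touches $\varphi$ from below at $a_j$. It equals $\varphi$ on $O_j$ by the maximum principle, proving part 3.

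On polynomials of degree $O(n)$, multiplication by $z$ and $n^{-1}d/dz$ are uniformly bounded in $\|\cdot\|_*$. Applying (8) and part 1 at each subtraction leading to (7) proves part 2. ∎

### 4.2 Profiles

A *norm* on $\mathbb Q^k$ will mean a real function $N$ on nonzero vectors satisfying

$$N(tv)=N(v)\quad(t\ne0),\qquad N(v+v')\le\max(N(v),N(v')).\tag{9}$$

Its sublevel sets, with $0$ added, form a flag of subspaces. A basis $(v_r)$ is *adapted* to $N$ if $N(\sum x_rv_r)=\max_{x_r\ne0}N(v_r)$. Any two flags, and hence any two norms, have a common adapted basis.

On $\Lambda^r\mathbb Q^k$ we use the largest norm satisfying $N(v_1\wedge\dots\wedge v_r)\le\sum N(v_i)$. The wedge products of an adapted basis give equality and form an adapted basis.

**Definition.** A *profile* is a family $u=(u_v)$ of subharmonic functions on $\mathbb C$, indexed by $v\in\mathbb Q^k\setminus0$, with three properties.

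**(P1)** The map $v\mapsto u_v$ satisfies (9).

**(P2)** For each $j=0,\dots,d$, we have $u_{\mathbf s_j}\le c_j\log|z-a_j|+O(1)$ near $a_j$. There are real constants $\kappa_j=\kappa_j(u)$ with

$$u_{e_j}=\operatorname{Re}\bar a_jz+c_j\log|z|+\kappa_j+o(1)\qquad(z\to\infty).$$

**(P3)** For every basis $B$, the *defect* $\delta_B=\sum_{v\in B}u_v-\Theta-\sum_j\kappa_j$ is nonnegative. Outside a finite set $Z$ containing the $a_j$, every point has a neighbourhood on which some $\delta_B$ vanishes identically.

Exchanging one vector of $B=(v_r)$ for $v=\sum x_rv_r$ gives

$$0\le\max_{x_r\ne0}u_{v_r}-u_v\le\delta_B.\tag{10}$$

Where $\delta_B\equiv0$, the basis is therefore adapted. The functions $u_{v_r}$ are harmonic there, because their sum is. We call them the *sheets* of $u$. Their values are the labels of the flag at $z$, counted with multiplicity. So the unordered set of sheets does not depend on $B$, and it continues along every path avoiding $Z$.

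A *frame* at a finite point $p$ is a basis $B$ such that:

- $\delta_B\to0$ at $p$;
- $B$ contains $\mathbf s_j$ whenever $a_j=p$, and $u_{\mathbf s_j}-c_j\log|z-p|$ has a finite limit at $p$;
- $u_v$ has a finite limit at $p$ for all other $v\in B$.

The frame at $\infty$ is the standard basis.

**Lemma 4.2.** Any two profiles have a common frame at each point. For each $j$, exactly one sheet at $a_j$ behaves like $c_j\log|z-a_j|$. All other sheets are bounded near every finite point.

*Proof.* On a finite cover of a punctured disc about $p$, the sheets are single valued, harmonic and bounded above. By Bôcher's theorem each has the form $\mu\log|z-p|+b+o(1)$ with $\mu\ge0$. Group them by the pair $(\mu,b)$.

Different groups are strictly ordered near $p$. Each $u_v$ is continuous and everywhere equal to some sheet, so it stays in one group. The groups thus define a flag independent of $z$, and any basis adapted to it has defect tending to zero.

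By (P3), the numbers $\mu$ of linearly independent vectors sum to at most $\sum_{a_j=p}c_j$. By (P2), the vectors $\mathbf s_j$ with $a_j=p$ exhaust this sum. So they have $\mu=c_j$, and vectors outside their span have $\mu=0$. There are at most two such vectors, and their $c_j$ differ. The flags of all profiles therefore begin with the same subspaces, spanned by these vectors. A common adapted basis containing them is a common frame. ∎

**Lemma 4.3 (comparison).** Let $u,\tilde u$ be profiles, and let $\mathcal M$ be the multiset $\{\tilde\kappa_j-\kappa_j\}$.

1. At any nonexceptional point, the differences $\tilde u_v-u_v$ over a common adapted basis form $\mathcal M$. So do their limits at any $p$, over a common frame at $p$.
2. For all $v$, $\tilde u_v\le u_v+\max\mathcal M$.
3. The sheets can be paired so that their differences are the constants in $\mathcal M$. At almost every point, a common adapted basis induces such a pairing.

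*Proof.* The sum of the $r$ largest differences at $z$ equals

$$\max_{\omega\in\Lambda^r\mathbb Q^k\setminus0}\big(\tilde u_\omega(z)-u_\omega(z)\big).$$

Locally it suffices to let $\omega$ run over wedge products of a basis with zero defect for $u$. Then $u_\omega$ is harmonic and $\tilde u_\omega$ is a finite maximum of harmonic functions. So the displayed function is subharmonic off a finite set.

By (10), at each point of the sphere it tends to the corresponding finite sum for a common frame. It is therefore bounded, hence constant. Evaluating at infinity gives parts 1 and 2.

At each point, a common adapted basis pairs the sheets so that their differences at that point lie in $\mathcal M$. Outside a null set, each such equality of harmonic functions holds identically. This gives part 3. ∎

### 4.3 Limits are profiles

**Lemma 4.4.** Let $f=f_n\in\mathcal Y_0\setminus0$ be normalized by $\max_j\max_{|z|\le1}|f_j|=1$. Along a subsequence, the exponents $u_v$ of $f\cdot v$ form a profile. The complex gradients $2\partial H$ of its sheets are the $k$ distinct branches of a polynomial equation. The functions $2\partial u_{e_j}$ are pairwise distinct on a set $X$ of density one at infinity.

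*Proof.* A diagonal argument gives exponents $u_v$, possibly identically $-\infty$, satisfying (P1). The Schwarz lemma gives the first part of (P2). The degree bounds give $u_{e_j}\le\operatorname{Re}\bar a_jz+c_j\log^+|z|+O(1)$.

*Step 1: the Wronskian.* Let $J=\{j:u_{e_j}\not\equiv-\infty\}$, which is nonempty. For $j\in J$ we have $2\partial u_{e_j}=\bar a_j+C_{\mu_j}$, where the Riesz measure $\mu_j$ has mass $b_j\le c_j$. As $R\to\infty$, $RC_{\mu_j}(Rz)\to b_j/z$ in $L^1_{\rm loc}$.

The pairs $(a_j,b_j)$ are distinct. Indeed, if $a_j=0$ with $j\ge1$, then $d\ge2$, and $W\mid f_0$ gives $b_0\ge\sum_{i\ge1}c_i>b_j$. Hence the gradients are distinct on a set $X$ of density one at infinity.

Let $\mathsf w$ be an exponent of the Wronskian of $(f_j)_{j\in J}$. For every basis $B$ of $\mathbb Q^J$, Hartogs' lemma gives $\mathsf w\le\sum_{v\in B}u_v$. By (2) and the Vandermonde formula, equality holds a.e. on $X$ for the standard basis. In particular $\mathsf w\not\equiv-\infty$, and its Riesz mass is at most $\sum_Jc_j$.

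The vector $\mathbf s=\sum_Je_j$ has $u_{\mathbf s}=u_{\mathbf s_0}$. So $\mathsf w$ has mass at least $c_0$ at the origin, which forces $0\in J$. If $J=\{0\}$, there is further mass at a nonzero $a_j$, which is impossible. Thus $\mathbf s$ and $e_0$ are independent. A basis containing both shows that the mass is at least $\sum_{j=0}^dc_j$.

So $J=\{0,\dots,d\}$. Moreover $\mathsf w-\Theta$ is subharmonic and bounded above, hence a constant $\kappa$. We obtain $\sum_Bu_v\ge\Theta+\kappa$ for every basis $B$.

The functions $\beta_j=u_{e_j}-\operatorname{Re}\bar a_jz-c_j\log|z|$ are therefore bounded and subharmonic near infinity. Their means over large annuli tend to $\kappa_j:=\limsup_{z\to\infty}\beta_j$. We have $\sum\beta_j\ge\kappa+o(1)$, with equality a.e. on $X$. Averaging gives $\sum\kappa_j=\kappa$, and then $\beta_j\to\kappa_j$. This proves (P2) and $\delta_B\ge0$.

*Step 2: the differential equation.* By (7), the $k+1$ rows $(zA)^kf^{(s)}$, $0\le s\le k$, are combinations of $k$ rows with polynomial coefficients of bounded degree. So there is a nontrivial relation

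$$\sum_{s=0}^kb_{s,n}(z)\,n^{-s}f^{(s)}=0\tag{11}$$

with polynomials $b_{s,n}$ of bounded degree. After normalizing and passing to a subsequence, $\sum b_{s,n}y^s\to G(z,y)\ne0$. By (2), $G(z,\cdot)$ has the $k$ distinct roots $2\partial u_{e_j}(z)$ for a.e. $z\in X$. So it has $k$ distinct finite roots $\eta_r$ off a finite set $Z$, which we take to contain the $a_j$.

Near $z_0\notin Z$, equation (11) has a basis of scalar solutions $\psi_r$ with

$$n^{-1}\log|\psi_r|\to H_r:=\operatorname{Re}\int_{z_0}^z\eta_r\quad\text{uniformly}.$$

We recall the WKB argument. Conjugating the companion system by the Vandermonde matrix of the roots gives $\Psi'/n=(\operatorname{diag}\eta+R_n)\Psi$, with $R_n\to0$ uniformly. The ratios $x=\Psi/\Psi_r$ satisfy

$$x_s'/n=(\eta_s-\eta_r)x_s+(R_nx)_s-x_s(R_nx)_r\qquad(s\ne r).$$

Take a small thin rhombus centred at $z_0$ whose long diagonal is transversal. Integrate each equation along segments from the end of that diagonal from which $H_s-H_r$ decreases. The resulting linear integral operators are bounded uniformly in $n$. The contraction principle gives a holomorphic solution with $x_s\to0$ for $s\ne r$. Integrating $\Psi_r'/(n\Psi_r)=\eta_r+(R_nx)_r$ gives $\psi_r$.

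Expand each $f\cdot v$ in this basis, and pass to a subsequence along which $n^{-1}\log$ of the modulus of every coefficient converges. Off a null set one term dominates, so near $z_0$,

$$u_v=\max_r\,(H_r+N_r(v)).$$

Here each $N_r$ satisfies (9), with values in $[-\infty,\infty)$.

*Step 3: a basis with zero defect.* Describe the flags of the $N_r$ by rational linear forms. We get finitely many forms $\xi_\alpha$ and harmonic functions $h_\alpha$, each equal to some $H_r$ plus a constant, such that

$$u_v=\max\{h_\alpha:\xi_\alpha(v)\ne0\}.$$

At each point,

$$\min_B\sum_{v\in B}u_v=\max\Big\{\sum_{\alpha\in I}h_\alpha:(\xi_\alpha)_{\alpha\in I}\text{ is a basis of the dual space}\Big\}.\tag{12}$$

A nonzero term of $\det(\xi_\alpha(v))$ gives "$\ge$". For a maximizing $I$ with dual basis $(v_\alpha)$, exchanging one form shows that $\xi_\beta(v_\alpha)\ne0$ implies $h_\beta\le h_\alpha$. So $u_{v_\alpha}=h_\alpha$, which gives "$\le$".

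By (12), $\min_B\delta_B$ is subharmonic off $Z$. It is bounded above: use the standard basis near infinity, and a basis containing $\mathbf s_0$ and $e_0$ elsewhere. It vanishes a.e. on $X$, so it vanishes identically.

By the maximum principle, a set $I$ maximizing at $z_0$ now maximizes throughout a neighbourhood. Its dual basis has zero defect there, which proves (P3). The gradients of the sheets are roots of $G$. All $k$ roots occur on $X$, and hence everywhere by continuation. ∎

### 4.4 The spectral curve

By Lemmas 4.3 and 4.4, the sheets of all profiles have the same gradients. They are the branches of one reduced curve $F(z,y)=0$, of degree $k$ in $y$ and without vertical components.

**Lemma 4.5.** This curve is the Zariski closure of $\{(z,\bar z):z\in\partial K\}$. Its branches at infinity are $y=\bar a_j+c_j/z+\cdots$, for $0\le j\le d$. The $j$th of these lies on the same irreducible component as the branch $y\sim c_j/(z-a_j)$ at $a_j$.

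*Proof.* Every component of $\mathbb C\setminus K$ is some $O_j$. On any other component, $Q/2-\varphi$ would be nonnegative, strictly subharmonic, and zero on the boundary.

By Lemma 4.1, the graph of $S$ over $O_j$ lies on an irreducible component of $F=0$. Since $Q/2-\varphi$ is minimal on $K$, we have $S=\bar z$ there. So this component contains the infinite set $\{(z,\bar z):z\in\partial O_j\}$. It is therefore the Zariski closure of that set, and is invariant under $(z,y)\mapsto(\bar y,\bar z)$.

This involution exchanges the two types of branch in the statement. The graph of $S$ contains the polar branch if $j\ge1$, and the branch at infinity if $j=0$. So the component contains both. We have found $k$ distinct branches at infinity, so there are no other components. ∎

### 4.5 The minimum principle

**Proposition 4.6.** Among the profiles with $\kappa_0=0$ there is a pointwise smallest one, $u^{\min}$. Along the full sequence,

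$$n^{-1}\log|P_n|\to u^{\min}_{e_0}-\sum_{j\ge1}c_j\log|z-a_j|\quad\text{in }L^1_{\rm loc}.$$

*Proof.* By Lemmas 4.1 and 4.4, any subsequence has a further one along which the exponents of each $Y_i$ form a profile $u^i$. Here we use that, for polynomials of degree $O(n)$, the norm $\|\cdot\|_*$ and the maximum on the unit disc agree within a factor $e^{O(n)}$. We may also assume that the limits

$$\alpha_{ij}=\lim n^{-1}\log\max|\text{coefficients of }\Gamma_{ij}|\in[-\infty,\rho_i-\rho_j]$$

exist.

Let $u$ be any profile, with constants $\kappa_j$, and put $\phi_i=\max_j(\kappa_j(u^i)-\kappa_j)$. Since the polynomial in $Y_{ii}$ is monic, Jensen's formula gives $\kappa_i(u^i)\ge0$. Hence $\phi_i\ge-\kappa_i$. We shall prove

$$\phi_i=-\kappa_i.\tag{13}$$

For $i=0$ this gives $\kappa_0(u^0)=0$ and, by Lemma 4.3, $u^0\le u-\kappa_0$. So $u^0$ is the smallest normalized profile, whatever the subsequence. Since $Y_{00}=WP_n$, the proposition follows.

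*Step 1: rescaling.* The following minimization is modelled on Langton's semistable reduction. Choose $w\in\mathbb R^k$ minimizing $\sum w_i$ subject to

$$w_i\ge\phi_i,\qquad w_i\ge\alpha_{ij}+w_j\quad\text{for all }i,j.\tag{14}$$

These constraints are satisfied by $\rho_i$ plus a large constant, so a minimizer exists. Put $\hat Y_i=e^{-nw_i}Y_i$. These rows satisfy (7) with $\hat\Gamma_{ij}=e^{n(w_j-w_i)}\Gamma_{ij}$, whose coefficients are at most $e^{o(n)}$.

Pass to a subsequence along which every combination $\sum x_i\hat Y_i$, $x\in\mathbb Q^k$, has exponents. Its constant $\kappa_j$, possibly $-\infty$, satisfies (9) as a function of $x$. So it is maximal off a proper subspace. Hence some combination $f$ has a profile $\tilde u$ with

$$\tilde\kappa_j=\max_i(\kappa_j(u^i)-w_i)\le\kappa_j\quad\text{for all }j.$$

By Lemma 4.3, $u^i-w_i\le\tilde u\le u$.

Let $J=\{j:\tilde\kappa_j=\kappa_j\}$ and $r=|J|$. Then $r\ge1$, since otherwise all $w_i$ could be lowered. By (7) and the Cauchy–Binet formula,

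$$\operatorname{Wr}(f_j)_{j\in J}=\sum_{|I|=r}b_I(z)\det(\hat Y_{ij})_{i\in I,\,j\in J},\tag{15}$$

where $|b_I|\le e^{o(n)}$ locally uniformly off the $a_j$. On the set $X$ of Lemma 4.4, the left side has exponent $\sum_J\tilde u_{e_j}$.

If $r=k$, then (6), (15) and (P3) give $\sum\kappa_j\le-\sum w_j$. Since $w_i\ge\phi_i\ge-\kappa_i$, this proves (13).

Suppose instead that $r<k$, and put $\theta=\min_{j\notin J}(\kappa_j-\tilde\kappa_j)>0$. We derive a contradiction. Fix $\epsilon$ much smaller than $\theta$. Constants in $O(\epsilon)$ will depend only on $k$.

*Step 2: local minors.* Let $h$ be the sum of the $r$ sheets common to $u$ and $\tilde u$. These sheets form a union of irreducible components of $F=0$, and at infinity they are the branches indexed by $J$. By Lemmas 4.2 and 4.5, $h-\Theta_J$ is bounded and harmonic off a finite set. Hence $h=\Theta_J+\sum_J\kappa_j$. This is the exponent of

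$$E=\prod_{j\in J}(z-a_j)^{m_j}e^{n(\bar a_jz+\kappa_j)}.$$

At each point $p$ of the sphere, choose a common frame $(v_{p,l})$ for $u$ and $\tilde u$. Order it so that $\tilde u_v-u_v$ tends to $0$ for the first $r$ vectors. For the others the limit is at most $-\theta$. Put $\omega_p=v_{p,1}\wedge\dots\wedge v_{p,r}$.

Choose a disc $U_p$ about $p$ on which both defects are less than $\epsilon$ and these differences are within $\epsilon$ of their limits. Require that its closure contain no exceptional point of either profile, and not $\infty$, apart from $p$ itself. Keep finitely many $p$ such that smaller concentric discs $U_p'$ cover the sphere. The point $\infty$ is necessarily one of them.

At almost every point, a common adapted basis induces a basis of $\Lambda^r\mathbb Q^k$ in which one element has $\tilde u=u=h$, while all others have $\tilde u\le u-\theta$. By (10), $\tilde u_{\omega_p}\ge u_{\omega_p}-O(\epsilon)$. So the first element determines $\tilde u_{\omega_p}$. On $U_p\setminus\{p\}$ we get

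$$\tilde u_{\omega_p}=h,\qquad u_{\omega_p}=h+O(\epsilon),\qquad\sum_{l\le r}\tilde u_{v_{p,l}}=h+O(\epsilon).\tag{16}$$

Comparing logarithmic singularities shows that $\mathbf s_j$ is among the first $r$ vectors whenever $a_j=p$ and $j\in J$. Hence, for $|I|=r$,

$$\Delta_{I,p}=E^{-1}\det(\hat Y_i\cdot v_{p,l})_{i\in I,\,l\le r}$$

is holomorphic on $U_p$. This holds also for $p=\infty$, by the degree bounds. Since $\lambda_j(Y_i)=\delta_{ij}$, we have $\Delta_{I,\infty}(\infty)=0$ for $I\ne J$.

*Step 3: these minors are exponentially small for $I\ne J$.* On an overlap $U_p\cap U_q$, expand $\omega_q=\sum_L\gamma_L\bigwedge_{l\in L}v_{p,l}$. The coefficients are independent of $n$. If $\gamma_L\ne0$, then (10) and (16) give $\sum_Lu_{v_{p,l}}\le h+O(\epsilon)$. If also $L\ne\{1,\dots,r\}$, it follows that

$$\sum_{l\in L}\tilde u_{v_{p,l}}\le h-\theta+O(\epsilon).$$

Since $\tilde u_{\omega_q}=h$, the coefficient $\gamma_{pq}$ of $\omega_p$ is nonzero. Hartogs' lemma gives, uniformly on the overlap,

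$$\Delta_{I,q}=\gamma_{pq}\Delta_{I,p}+O(e^{-n\theta/2}).\tag{17}$$

Fix $I\ne J$ and let $M_n=\max_p\sup_{U_p'}|\Delta_{I,p}|$. Suppose $M_ne^{n\theta/2}\to\infty$ along a subsequence. By (17), the functions $\Delta_{I,p}/M_n$ are bounded on the larger discs $U_p$. They have subsequential limits $g_p$, not all zero, with $g_q=\gamma_{pq}g_p$.

By connectedness no $g_p$ vanishes identically. The forms $dg_p/g_p$ glue to a meromorphic differential on the sphere. Its residues are nonnegative, and the residue at infinity is positive. This contradicts the residue theorem. Hence

$$M_n=O(e^{-n\theta/2})\qquad(I\ne J).\tag{18}$$

*Step 4: lowering $w$.* Choose a compact annulus $\mathcal D\subset U_\infty'$ meeting $X$ in positive measure. Take it so far out that the error terms in (P2) for $u,\tilde u,u^0,\dots,u^d$ are less than $\epsilon$. The matrix $\mathsf M_{ij}=\hat Y_{ij}e^{-nu_{e_j}}$ has entries at most $e^{o(n)}$ on $\mathcal D$.

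By (15) and (18), its block $\mathsf M_{JJ}$ satisfies $|\det\mathsf M_{JJ}|\ge e^{-O(\epsilon)n}$ on sets $\mathcal D_n\subset\mathcal D$ whose areas are bounded below. Cramer's rule and (18) then give

$$|\mathsf M_{ij}|\le e^{-n\theta/3}\quad\text{on }\mathcal D_n\qquad(i\notin J,\ j\in J).$$

So for $i\notin J$ we have $\kappa_j(u^i)-w_i\le\kappa_j-\theta/4$ when $j\in J$. The same holds when $j\notin J$, by the definition of $\theta$. Thus

$$\phi_i\le w_i-\theta/4\qquad(i\notin J).$$

By Lemma 4.3, $u^i-w_i\le u-\theta/4$ for these $i$. Hartogs' lemma gives the corresponding bound for the rows $\hat Y_i$ and their derivatives on $\mathcal D$. Take the columns $J$ in (7) for such an $i$, and invert $\mathsf M_{JJ}$. This gives $|\hat\Gamma_{ij}|\le e^{-n\theta/5}$ on $\mathcal D_n$ for $j\in J$. These polynomials have bounded degree, so their coefficients are exponentially small too. Hence

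$$\alpha_{ij}+w_j<w_i\qquad(i\notin J,\ j\in J).$$

We can now lower all $w_i$ with $i\notin J$ by a common small amount without violating (14). This contradicts minimality, so $r=k$. ∎

Profiles depend only on the $a_j$ and $c_j$. Theorem 2 follows from Proposition 4.6, Lemma 4.5 and Theorem 1. ∎

## 5. Proof of Theorem 4

Let $\xi_m$ be independent and uniform on $[-1,1]$. Put $\chi(r)=e^{-1/(r-R)}$ for $r>R$, and $\chi(r)=0$ otherwise. Define $Q=|z|^2+q$, where $q=0$ on $|z|\le R$ and

$$q(z)=\tau\,\chi(|z|)\sum_{m\ge1}\xi_me^{-\sqrt m}\operatorname{Re}(R/z)^m\qquad(|z|>R).$$

For small fixed $\tau>0$, every realization has the stated regularity, convexity and droplet, and satisfies $|q|\le\chi/10$. We show that almost every realization has the stated zero distribution.

Put $\pi_j=\sqrt{n^j/j!}\,z^j$ and $\epsilon_j=\pi_j(R)e^{-nR^2/2}$. For $j\le n$ we have $\epsilon_j\le e^{-cn}$ with $c>0$. If $|z|=R+x$ with $x>0$, then $\chi\le x$. Since $R\ge2$, for $j,l\le n$ we get

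$$|\pi_j\pi_l|\,e^{-n|z|^2+n|q|}\le\epsilon_j\epsilon_l\,e^{-1.4Rnx}.$$

We also use Laplace's estimate $\int_0^\infty e^{-a/x-bnx}(R+x)\,dx=e^{-(2+o(1))\sqrt{abn}}$.

Let

$$\mathcal G_{jl}=\frac n\pi\int\pi_l\bar\pi_j\,(e^{-nq}-1)\,e^{-n|z|^2}dA,$$

and let a dot denote $\partial/\partial\xi_m$. For large $n$, uniformly in $\xi$ and $m$, the estimates above give $|\mathcal G_{jl}|\le\epsilon_j\epsilon_l$ and $|\dot{\mathcal G}_{jl}|\le e^{-\sqrt m}\epsilon_j\epsilon_l$.

Write the orthogonal polynomial as $p=\pi_n+\sum_{j<n}x_j\pi_j$. Orthogonality says $x_j=-\mathcal G_{jn}-\sum_{l<n}\mathcal G_{jl}x_l$. A Neumann series gives

$$|x_j|\le2\epsilon_j\epsilon_n,\qquad\dot x_j=-\dot{\mathcal G}_{jn}+O(e^{-cn}e^{-\sqrt m}\epsilon_j\epsilon_n).$$

In the integral for $\dot{\mathcal G}_{jn}$, replace $e^{-nq}$ by $1$. The error is at most $e^{-\sqrt m}\epsilon_j\epsilon_ne^{-(2+o(1))\sqrt{2.8Rn}}$. By angular integration, the remaining integral vanishes unless $j=n-m$. In that case its modulus is at least $e^{-\sqrt m}\epsilon_j\epsilon_ne^{-(2+o(1))\sqrt{2Rn}}$.

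Fix $z\ne0$ and put $M=\epsilon_n\max_{j<n}\epsilon_j|\pi_j(z)|$. Then $|p(z)-\pi_n(z)|\le2nM$. Choose $m=n-j$ for a maximizing $j$. Since $2.8>2$, the preceding estimates give $\dot p(z)=(1+o(1))\Lambda$ uniformly in $\xi$, where $\Lambda$ is nonrandom and $|\Lambda|\ge e^{-o(n)}M$. Conditioning on all variables except $\xi_m$, we obtain for every $\delta>0$

$$\mathbb P\big(|p(z)|\le e^{-\delta n}M\big)\le e^{-\delta n+o(n)}.$$

Borel–Cantelli and Fubini now show that, almost surely, for a.e. $z$ the monic polynomial satisfies

$$\lim n^{-1}\log|P_n(z)|=\lim n^{-1}\log\max\Big(|z|^n,\ R^ne^{-nR^2}\max_{j<n}\frac{(nR|z|)^j}{j!}\Big).$$

Let $r_0\in(0,1/R)$ be the unique solution of $\log r=Rr+\log R-R^2$ in that interval. By Stirling's formula, the limit equals $R|z|+\log R-R^2$ for $|z|\le r_0$, and $\log|z|$ for $|z|\ge r_0$.

The functions are subharmonic and locally bounded above, so the convergence holds in $L^1_{\rm loc}$. Taking Laplacians, the limiting zero measure has density $R/(2\pi|z|)$ on $|z|<r_0$. Its remaining mass $1-Rr_0$ is uniform on the circle $|z|=r_0$. ∎
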